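# Uniform BV estimates for hyperbolic systems with relaxation and convergence to nonlinear diffusion waves

Claude

*Autonomous unpublished manuscript*

**Abstract:** We prove a total variation bound, uniform in time and in the relaxation parameter, for entropy solutions of a general quasilinear $2\times2$ system with relaxation. The characteristic fields are genuinely nonlinear or linearly degenerate, and the strict subcharacteristic condition holds. The data need small amplitude and small variation on intervals of the relaxation length. Their total variation may be arbitrarily large, and no integrability is assumed. The result extends to a class of $N\times N$ systems and gives the zero relaxation limit in BV. For the $M_1$ model and the damped $p$-system, the solutions converge uniformly to the nonlinear diffusion wave, and for localized perturbations the $L^2$ rate $t^{-3/4}$ of the smooth theory persists in the presence of shocks. The proof splits the solution into a Lipschitz part, governed by an exact $L^1$ contraction, and a rough part whose Glimm functional decays exponentially.

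**Key Words:** $M_1$ model, relaxation, BV estimates, Glimm scheme, nonlinear diffusion waves.

**AMS Subject Classification:** 35L65, 35L67, 35B25, 35B40, 85A25.

## 1. Introduction and main results

In Lagrangian coordinates, the one-dimensional $M_1$ model of radiative transfer and the Euler equations with damping both take the form
$$
v_t-u_x=0,\qquad u_t+p(v)_x=-\alpha u+(g(u)f(v))_x, \tag{1.1}
$$
with $p'<0$ and $g(0)=g'(0)=0$. The Euler equations correspond to $g\equiv0$, and the $M_1$ model to
$$
p=\frac1{3v},\qquad f=\frac1v,\qquad g=\frac{u^2\sqrt{4-3u^2}}{2+\sqrt{4-3u^2}} .
$$
Hsiao and Liu [15] discovered that small smooth solutions of the damped Euler equations approach a self-similar solution of Darcy's law,
$$
\bar v_t=-\tfrac1\alpha\,p(\bar v)_{xx},\qquad \alpha\bar u=-p(\bar v)_x . \tag{1.2}
$$
Optimal rates were found in [23, 24], and Zhang and Zhu [25] obtained them for (1.1). In these works the perturbation is small in a Sobolev norm, so no shock ever forms.

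System (1.1) is a special case of the relaxation system of Liu [18],
$$
v_t+F_1(v,u)_x=0,\qquad u_t+F_2(v,u)_x=\tfrac1\varepsilon G_2(v,u). \tag{1.3}
$$
The natural class for solutions with shocks is BV. The basic question is whether a small total variation remains small for all time. By scaling, this is the same as asking for a BV bound independent of $\varepsilon$.

Let us recall what is known.

- Dafermos and Hsiao [10] obtained local BV solutions of balance laws, and global ones when the linearized source is strictly diagonally dominant. This never happens for (1.3), because $v$ is conserved.
- Bounds uniform in $\varepsilon$ are known for special structures. These include semilinear models such as that of Jin and Xin [22, 3], chromatography [4], and gas dynamics with the isothermal law $p=1/v$ [20, 6, 19, 1].
- For general fluxes, Dafermos [7, 8] and Dafermos and Pan [11] constructed global BV solutions by redistributing the damping. They impose additional smallness conditions of integral type, which are not preserved as $\varepsilon\to0$. These are the results closest to ours; see also [9, Chapter 16].
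- Compensated compactness [5] and relative entropy [13] give convergence results without controlling the variation.

To our knowledge the question has remained open for general fluxes, even for the damped $p$-system with $p=v^{-\gamma}$, $\gamma>1$. We answer it for the larger class
$$
U_t+F(U)_x=\tfrac1\varepsilon G(U),\qquad U(x,0)=U_0(x)\in\mathbb R^N,\quad N\ge2. \tag{1.4}
$$
Here $F$ and $G$ are smooth near $0$, and $G(0)=0$. Write $\mathbf 1=(1,\dots,1)$. We assume that the following holds after a linear change of variables.

**(H1)** $A=DF(0)=\operatorname{diag}(\lambda_1^0,\dots,\lambda_N^0)$ with $\lambda_1^0<\dots<\lambda^0_N$. Near $0$, each field is genuinely nonlinear or linearly degenerate, and there is an entropy pair $(\eta,q)$ with $D^2\eta>0$.

**(H2)** $\mathbf 1\cdot G\equiv0$, and the matrix $B=DG(0)=(b_{ij})$ satisfies $b_{ij}>0$ for $i\ne j$.

For (1.3), condition (H2) follows from $\partial_uG_2<0$ and the strict subcharacteristic condition, and a convex entropy always exists locally (Lemma 2.1). In general, the equilibria form a curve $E(v)$ parametrized by the conserved quantity $v=\mathbf 1\cdot U$. The equilibrium equation is
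$$
v_t+F_e(v)_x=0,\qquad F_e(v)=\mathbf 1\cdot F(E(v)). \tag{1.5}
$$
An *entropy solution* of (1.4) is a bounded weak solution in $C([0,\infty);L^1_{\rm loc})$ such that $\eta(U)_t+q(U)_x\le\varepsilon^{-1}D\eta(U)G(U)$ for $t>0$.

**Notations.** $|\cdot|$ is the $\ell^1$ norm on $\mathbb R^N$, $\|\cdot\|$ is the norm of $L^2(\mathbb R)$, and $\mathrm{TV}$ is the total variation in $x$. The positive constants $C$ and $c$ depend only on the system unless otherwise stated.

**Theorem 1.1.** *Assume (H1) and (H2). There are constants $\delta_0,C,c>0$, independent of $\varepsilon$, such that if*
$$
\delta:=\|U_0\|_{L^\infty}+\sup_x \mathrm{TV}(U_0;[x,x+\varepsilon])\le\delta_0, \tag{1.6}
$$
*then (1.4) has a global entropy solution satisfying, for all $t\ge0$,*
$$
\|U(t)\|_{L^\infty}+\sup_x\mathrm{TV}(U(t);[x,x+\varepsilon])\le C\delta,\qquad \mathrm{TV}\,U(t)\le C\,\mathrm{TV}\,U_0 . \tag{1.7}
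$$
*Moreover, $U=Z+W$, where*
$$
\varepsilon\|Z_x(t)\|_{L^\infty}\le C\delta,\qquad \varepsilon^{-1}\|W(t)\|_{L^1}+\mathrm{TV}\,W(t)\le Ce^{-ct/\varepsilon}\,\mathrm{TV}\,U_0 . \tag{1.8}
$$

**Remark 1.1.** If $\|U_0\|_{L^\infty}+\mathrm{TV}\,U_0\le\delta_0$, then (1.6) holds for every $\varepsilon>0$. If $\|U_0\|_{L^\infty}\le\delta_0/4$ and $\mathrm{TV}\,U_0$ is finite but arbitrarily large, then (1.6) holds for all small $\varepsilon$, since the supremum in (1.6) tends to the size of the largest jump. Data of infinite variation, such as periodic data, are also allowed. The data need not be in equilibrium, even at infinity.

The next two theorems concern the solutions given by Theorem 1.1.

**Theorem 1.2.** *Let $U_0\in BV$ and $\|U_0\|_{L^\infty}\le\delta_0/4$. As $\varepsilon\to0$, the functions $\mathbf 1\cdot U^\varepsilon$ converge in $C([0,T];L^1_{\rm loc})$, for every $T$, to the Kruzhkov solution $v$ of (1.5) with data $\mathbf 1\cdot U_0$. For each $t>0$, $U^\varepsilon(t)\to E(v(t))$ in $L^1_{\rm loc}$. In addition, for every $\varepsilon$ and any two data satisfying (1.6),*
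$$
\|U(t)-U'(t)\|_{L^1}\le C\|U_0-U_0'\|_{L^1}+C\varepsilon(\mathrm{TV}\,U_0+\mathrm{TV}\,U_0'). \tag{1.9}
$$

We now return to (1.1), with smooth $p,f,g$, near a state $(v_*,0)$. Both fields are genuinely nonlinear there exactly when
$$
p''(v_*)+p'(v_*)g''(0)f(v_*)\neq0. \tag{1.10}
$$
For the $M_1$ model the left side equals $1/(3v_*^3)$. The characteristic speeds are $\pm\sqrt{-p'(v_*)}$ and the equilibrium flux is zero. Theorem 1.1 therefore applies to $(v-v_*,u)$ with $\varepsilon=1/\alpha$.

Let $(v_0,u_0)\in BV$ have limits $(v_\pm,u_\pm)$ at $\pm\infty$. Let $\bar v=\varphi((x+x_0)/\sqrt{1+t})$ be the solution of (1.2) with $\varphi(\pm\infty)=v_\pm$. Following [15], fix $m_0\in C_0^\infty$ with integral one, and put
$$
\hat v=-\frac{u_+-u_-}{\alpha}e^{-\alpha t}m_0,\qquad \hat u=e^{-\alpha t}\Big(u_-+(u_+-u_-)\int_{-\infty}^xm_0\Big),
$$
$$
V=\int_{-\infty}^x(v-\bar v-\hat v)\,dy,\qquad z=u-\bar u-\hat u .
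$$

**Theorem 1.3.** *Assume (1.10), and let $(v_0-v_*,u_0)\in BV$ satisfy (1.6) with $\varepsilon=1/\alpha$ and $\delta$ sufficiently small. Then*
$$
\lim_{t\to\infty}\|(v-\bar v)(t)\|_{L^\infty}=0. \tag{1.11}
$$
*If, for some $x_0$, the functions $V(0)$, $V_x(0)$ and $z(0)$ belong to $L^1$, then*
$$
\|V(t)\|\le C(1+t)^{-\frac14},\qquad \|(v-\bar v)(t)\|\le C(1+t)^{-\frac34},\qquad \int_0^t(1+s)^2\|z(s)\|^2ds\le C(1+t)^{\frac12}. \tag{1.12}
$$
*Here $C$ may depend on $\alpha$ and on the data.*

**Remark 1.2.** The first two rates in (1.12) are those obtained in [24, 25] for small smooth perturbations. The third is their rate $\|z\|\le Ct^{-5/4}$ in averaged form. No integral norm of the perturbation has to be small, and (1.11) needs no integrability at all.

**Remark 1.3.** The amplitude is assumed small throughout. This includes $|u_\pm|$, which may be large in [25]. We do not treat systems with several conserved quantities. We also do not discuss uniqueness, for which see [2].

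The difficulty is that the source turns waves of one family into waves of the others forever. Glimm's interaction potential is thus continually replenished. The usual estimate loses a factor $1+C\delta$ in each relaxation time, and nothing compensates for this loss. We overcome it in three steps.

First, for solutions with small *gradient* there is no loss at all. If the eigenvectors are normalized by the conserved quantity, the nonlinear terms can be absorbed into a quasimonotone linear system with zero column sums. This gives an exact $L^1$ contraction of the kind known for semilinear models [22].

Second, we write $U$ as a forced solution $Z$ with small gradient plus a rough remainder. The off-diagonal part of the source is handed over to $Z$, so that the remainder is strictly damped. We use here a localized form of Dafermos' redistribution of damping [7], which rests on the compensating matrix of Kawashima [16]. Since the forcing of $Z$ decays exponentially, the first step controls $Z$ for all time.

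Third, the remainder is constructed by a random choice scheme of the type used in [10]. The damping allows us to localize the interaction potential. This is why only local smallness of the variation is needed.

Section 2 contains preliminaries. Theorem 1.1 is proved in Section 3, and Theorems 1.2 and 1.3 in Section 4.

## 2. Preliminaries

By (H2), the columns of $B$ sum to zero, so $a:=\min_i(-b_{ii})>0$. By the Perron–Frobenius theorem, $\ker B$ is spanned by a vector with positive components, and all eigenvalues of $B$ on the invariant hyperplane $\mathbf 1^\perp$ have negative real part. The implicit function theorem gives the curve $E$, with $G(E(v))=0$ and $\mathbf 1\cdot E(v)=v$. All components of $E'(0)$ are positive.

**Lemma 2.1.** *Let (1.3) be strictly hyperbolic at an equilibrium where $\partial_uG_2<0$ and $\lambda_1^0<F_e'<\lambda_2^0$. Then (H2) holds in a basis of eigenvectors, and there is a strictly convex entropy near the equilibrium.*

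*Proof.* We have $\partial_uF_1\ne0$, since otherwise $F_e'=\partial_vF_1$ would be an eigenvalue. Take the eigenvectors $r_i=(1,(\lambda_i^0-\partial_vF_1)/\partial_uF_1)$. In this basis $v$ is the sum of the coordinates, and
$$
DG\,r_i=\partial_uG_2\,\frac{\lambda_i^0-F_e'}{\lambda_2^0-\lambda_1^0}\,(r_2-r_1).
$$
Hence $b_{12},b_{21}>0$. The local existence of convex entropies for strictly hyperbolic $2\times2$ systems is classical [9, Chapter 12]. ∎

Fix $\Lambda$ larger than the moduli of all characteristic speeds near $0$.

**Lemma 2.2.** *There is $\kappa_0>0$ with the following property. Let $\bar A(x,t)$ be Lipschitz and $\bar B(x,t)$ be measurable, with $\mathbf 1^{T}\bar B=0$ and*
$$
|\bar A-A|+|\bar A_x|+|\bar A_t|+|\bar B-B|\le\kappa\le\kappa_0 .
$$
*Let $\bar\lambda_i,\bar r_i$ be the eigenvalues and eigenvectors of $\bar A$, normalized by $\mathbf 1\cdot\bar r_i=1$. Suppose that a locally Lipschitz function $\Theta=\sum\xi_i\bar r_i$ solves*
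$$
\Theta_t+(\bar A\Theta)_x=\bar B\Theta+H,\qquad H=\textstyle\sum H_i\bar r_i .
$$
*Then*
$$
\xi_{i,t}+(\bar\lambda_i\xi_i)_x=\sum_j\tilde b_{ij}\xi_j+H_i,\qquad |\tilde b_{ij}-b_{ij}|\le C\kappa, \tag{2.1}
$$
$$
\sum_i\big[(\xi_i^+)_t+(\bar\lambda_i\xi_i^+)_x\big]\le\sum_iH_i^+, \tag{2.2}
$$
*where $\xi^+=\max\{\xi,0\}$. Inequality (2.2) also holds with absolute values in place of positive parts.*

*Proof.* Substitution gives (2.1), with $\tilde b_{ij}$ defined by
$$
\sum_i\tilde b_{ij}\bar r_i=\bar B\bar r_j-\bar r_{j,t}-\bar\lambda_j\bar r_{j,x}. \tag{2.3}
$$
For small $\kappa_0$, the off-diagonal entries $\tilde b_{ij}$ are positive. Multiply (2.3) by $\mathbf 1$. Since $\mathbf 1\cdot\bar r_j$ is constant, we obtain $\sum_i\tilde b_{ij}=0$.

Let $I=\{i:\xi_i>0\}$. The sum $\sum_{i\in I}\tilde b_{ij}$ is nonpositive if $j\in I$ and nonnegative otherwise. Hence $\sum_{i\in I}\sum_j\tilde b_{ij}\xi_j\le0$, which proves (2.2). Adding the same inequality for $-\Theta$ gives the last assertion. ∎

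We shall apply this lemma to differences $\Theta=Z-Z'$ of Lipschitz solutions of forced equations. Then $\bar A$ and $\bar B$ are the averages of $DF$ and $DG$ over the segment from $Z'$ to $Z$. Integrating (2.2) over backward cones of speed $\Lambda$ gives a comparison principle and an $L^1$ estimate.

Next we recall the estimates of Lax and Glimm; see [14] and [9, Chapters 9 and 13]. For $U_l,U_r$ near $0$, the Riemann problem for $U_t+F(U)_x=0$ has a self-similar solution consisting of $N$ waves and satisfying the entropy inequality. We measure the $i$-wave by the jump of the $i$-th coordinate across it, and write $\Omega(U_l,U_r)\in\mathbb R^N$ for the vector of strengths. Put
$$
\mathcal D(\beta,\beta')=\sum|\beta_i||\beta'_j| ,
$$
where the sum is over approaching pairs. This means that $i>j$, or that $i=j$ is a genuinely nonlinear field and at least one of the two waves is a shock.

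**Lemma 2.3** (Lax, Glimm). *One has $\Omega(U_l,U_r)=\mathcal M(U_l,U_r)(U_r-U_l)$, where $\mathcal M$ is Lipschitz and $\mathcal M(0,0)=I$. If $\beta=\Omega(U_l,U_m)$ and $\beta'=\Omega(U_m,U_r)$, then*
$$
|\Omega(U_l,U_r)-\beta-\beta'|\le C\mathcal D(\beta,\beta').
$$

In each argument, $\mathcal D$ is subadditive, and it is additive on vectors whose components have the same signs. It is Lipschitz in $\beta$ with constant $|\beta'|$, and Lipschitz in $\beta'$ with constant $|\beta|$.

Finally we introduce local norms. Set $\mu=\min\{1,a/(4\Lambda)\}$. A *weight* is either $\omega\equiv1$ or one of the functions $\omega=e^{-\mu|x-y|}$, $y\in\mathbb R$. Define
$$
\|w\|_\omega=\int\omega|w|\,dx+\int\omega\,|dw|,\qquad \|w\|_{2,\omega}=\|w\|_\omega+\|w_x\|_\omega .
$$
Let $\|w\|_*$ and $\|w\|_{2,*}$ be the suprema of these quantities over the exponential weights. Summation over unit intervals gives
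$$
\|w\|_{L^\infty}\le C\|w\|_*,\qquad \|ww'\|_\omega\le C\|w\|_*\|w'\|_\omega . \tag{2.4}
$$
Fix a smooth probability density $\rho$ supported in $[-1,1]$, and put $\rho_h=h^{-1}\rho(\cdot/h)$. Let $K$ be the compactly supported function whose derivative is the Dirac mass at $0$ minus $\rho$. Then
$$
(K*w)_x=w-\rho*w,\qquad \|K*w\|_{2,\omega}+\|\rho*w\|_{2,\omega}\le C\|w\|_\omega . \tag{2.5}
$$

## 3. Proof of Theorem 1.1

After the scaling $(x,t)\mapsto(x/\varepsilon,t/\varepsilon)$ we may take $\varepsilon=1$. Put $T_\omega=\int\omega|dU_0|$. By (1.6), $T_\omega\le C\delta$ for every exponential weight.

### 3.1 Splitting of the system

Define the matrix $M$ by $M_{ii}=0$ and $M_{ij}=b_{ij}/(\lambda_i^0-\lambda_j^0)$ for $i\ne j$. Then
$$
B-AM+MA=B_d:=\operatorname{diag}(b_{11},\dots,b_{NN}). \tag{3.1}
$$
For a pair of functions $(Z,Y)$ of $x$, set
$$
\Phi=MK*Y,\qquad X=Z+\Phi,\qquad \mathcal F=F(X+Y)-F(X),
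$$
$$
\begin{aligned}
S&=G(X+Y)-G(Z)-B\Phi-(F(X)-F(Z))_x-AM\rho*Y+M\mathcal F,\\
R&=B\Phi+AM\rho*Y-M\rho*\mathcal F-MK*S .
\end{aligned}
$$
We shall solve the coupled system
$$
Z_t+F(Z)_x=G(Z)+R,\qquad Y_t+\mathcal F_x=S, \tag{3.2}
$$
with the data
$$
Y_0=U_0-\rho*U_0,\qquad Z_0=\rho*U_0-MK*Y_0 . \tag{3.3}
$$

If (3.2) holds, then $\Phi_t=MK*S-M\mathcal F+M\rho*\mathcal F$ by (2.5). Therefore $U=X+Y$ satisfies
$$
U_t+F(U)_x=G(Z)+R+(F(X)-F(Z))_x+\Phi_t+S=G(U). \tag{3.4}
$$
By (3.3), it also satisfies $U(0)=U_0$.

The next lemma shows that the source of $Y$ is diagonal to leading order, and that the forcing of $Z$ has one more derivative than $Y$. Define
$$
\mathcal N=S-B_dY-(DF(X+Y)-DF(X))X_x . \tag{3.5}
$$

**Lemma 3.1.** *If $\|Y\|_*+\|Z\|_{2,*}\le\kappa$ and $\kappa$ is small, then for every weight*
$$
\|\mathcal N\|_\omega\le C\kappa\|Y\|_\omega,\qquad \|R\|_{2,\omega}\le C\|Y\|_\omega . \tag{3.6}
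$$

*Proof.* We have $\Phi_x=M(Y-\rho*Y)$. By (3.1), the linear part of $S$ is
$$
BY-A\Phi_x-AM\rho*Y+MAY=B_dY .
$$
The remainder $S-B_dY$ is the sum of the four terms
$$
G(X+Y)-G(Z)-B(\Phi+Y),\qquad M(\mathcal F-AY),
$$
$$
-(DF(X)-A)\Phi_x,\qquad -(DF(X)-DF(Z))Z_x .
$$
Each of these, and also the last term in (3.5), is the product of $Y$, $\Phi$ or $\Phi_x$ with a matrix whose norm $\|\cdot\|_*$ is at most $C\kappa$. Thus (2.4) and (2.5) give the first estimate, together with $\|S\|_\omega+\|\mathcal F\|_\omega\le C\|Y\|_\omega$. The second estimate then follows from (2.5). ∎

**Proposition 3.1.** *If $\delta$ is small, then (3.2)–(3.3) has a global solution for which $U=X+Y$ is an entropy solution of (1.4). For every weight and every $t\geq 0$,*
$$
\|Y(t)\|_\omega+\|R(t)\|_{2,\omega}\le Ce^{-ct}T_\omega, \tag{3.7}
$$
$$
\|Z(t)\|_{2,*}+\|Z_t(t)\|_{L^\infty}\le C\delta,\qquad \mathrm{TV}\,Z(t)\le C\,\mathrm{TV}\,U_0 . \tag{3.8}
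$$

Theorem 1.1 follows from this proposition and (2.5), with $W=\Phi+Y$. The rest of the section proves the proposition.

### 3.2 Estimates of the regular part

In this subsection $R$ is a given function. It is smooth and compactly supported in $x$, and piecewise constant in $t$.

**Lemma 3.2.** *Let $Z(0)$ be smooth, with compactly supported derivative. Suppose that*
$$
\|Z(0)\|_{2,*}+\sup_{t\le T}\|R(t)\|_{2,*}+\int_0^T\|R(t)\|_{L^\infty}dt\le\vartheta .
$$
*If $\vartheta$ is small, independently of $T$, then $Z_t+F(Z)_x=G(Z)+R$ has a classical solution on $[0,T]$, and*
$$
\|Z(t)\|_{2,*}+\|Z_t(t)\|_{L^\infty}\le C\vartheta, \tag{3.9}
$$
$$
\mathrm{TV}\,Z(t)\le C\,\mathrm{TV}\,Z(0)+C\int_0^t\mathrm{TV}\,R(s)\,ds . \tag{3.10}
$$

*Proof.* A classical solution continues as long as $Z$ stays near $0$ and $Z_x$ stays bounded. It therefore suffices to prove the estimates under the a priori assumption $\|Z(t)\|_{2,*}\le\kappa$, where $\kappa\ge\vartheta$ is a fixed small number. Under this assumption $|Z|+|Z_x|+|Z_t|\le C\kappa$.

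*Step 1: the amplitude.* Let
$$
k(t)=C_1\vartheta+C_1\int_0^t\|R\|_{L^\infty}ds .
$$
Apply Lemma 2.2 to $\Theta=Z-E(k(t))$, for which $H=R-k'E'(k)$. The components of $E'(k)$ in the basis $\bar r_i$ are bounded below by a positive constant. So for large $C_1$ we have $\xi_i(0)\le0$ and $H_i\le0$. By (2.2), $\xi_i\le0$ at all times.

Comparison with $E(-k(t))$ gives in the same way $\mathbf 1\cdot Z\ge-k$. Hence
$$
\sum|\xi_i|=k-\mathbf 1\cdot Z\le2k ,
$$
and so $\|Z(t)\|_{L^\infty}\le C\vartheta$.

*Step 2: the first derivative.* Apply Lemma 2.2 to $\Theta=Z_x=\sum w_ir_i(Z)$, with $\bar A=DF(Z)$, $\bar B=DG(Z)$ and $H=R_x$. Integration of (2.2), with absolute values, gives (3.10).

*Step 3: the second derivative.* By (2.3) and the equation for $Z$, the coefficients $\tilde b_{ij}$ are smooth functions of $(Z,Z_x,R)$. Differentiating (2.1), we find
$$
(w_{i,x})_t+(\lambda_iw_{i,x})_x=\sum_jb_{ij}w_{j,x}+O\big(\kappa|w_x|+|w|+|R_x|+|R_{xx}|\big).
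$$
Equation (2.1) also gives
$$
w_{j,t}+(\lambda_iw_j)_x=(\lambda_i^0-\lambda_j^0)w_{j,x}+O\big(\kappa|w_x|+|w|+|R_x|\big).
$$
The off-diagonal terms therefore cancel for $y=w_x-Mw$:
$$
y_{i,t}+(\lambda_iy_i)_x=b_{ii}y_i+O\big(\kappa|y|+|w|+|R_x|+|R_{xx}|\big).
$$
Since $\mu\Lambda\le a/4$, for an exponential weight and small $\kappa$ we obtain
$$
\frac d{dt}\int\omega|y|\le-\frac a2\int\omega|y|+C\int\omega|Z_x|+C\vartheta .
$$
It follows that
$$
\sup_t\int\omega|Z_{xx}|\le C\vartheta+C\sup_t\int\omega|Z_x| .
$$
For every $\zeta>0$ we have the interpolation inequality
$$
\int\omega|Z_x|\le\zeta\int\omega|Z_{xx}|+C_\zeta\|Z\|_{L^\infty}.
$$
Choosing $\zeta$ small and using Step 1, we get $\|Z\|_{2,*}\le C\vartheta$. This improves the a priori assumption when $\vartheta$ is small. The bound on $Z_t$ follows from the equation. ∎

### 3.3 Estimates of the rough part

Let $h>0$ be small, and put
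$$
\tau=h/\Lambda,\qquad x_j=jh,\qquad t_n=n\tau,\qquad I_j=(x_{j-1},x_{j+1}).
$$
Let $\theta_n$ be independent random variables, uniformly distributed in $(-1,1)$. The approximation $Y^n$ has a constant value $Y_j^n$ on each $I_j$ with $j+n$ odd.

To start, replace $U_0$ outside $[-1/h,1/h]$ by its values at the endpoints. This does not increase $T_\omega$. Let $Y^0$ consist of the cell averages of the resulting $Y_0$, and take
$$
Z(0)=\rho_h*(\rho*U_0-MK*Y^0).
$$
Then
$$
\|Y^0\|_\omega\le CT_\omega,\qquad \|Z(0)\|_{2,*}\le C\delta,\qquad \mathrm{TV}\,Z(0)\le C\,\mathrm{TV}\,U_0 . \tag{3.11}
$$

Given $(Z(t_n),Y^n)$, compute $X^n,\mathcal N^n,R^n$ from the formulas of Section 3.1, and proceed as follows.

1. On $[t_n,t_{n+1}]$, solve $Z_t+F(Z)_x=G(Z)+\rho_h*R^n$.
2. At each $x_j$ with $j+n$ even, solve the homogeneous Riemann problem with the states $X^n(x_j)+Y_{j\mp1}^n$. Denote its vector of strengths by $\gamma_j^n$. Let $X^n(x_j)+\tilde Y_j$ be its value at $(x_j+\theta_nh,t_{n+1})$.
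3. Set $Y_j^{n+1}=(I+\tau B_d)\tilde Y_j+\tau\mathcal N_j^n$, where $\mathcal N_j^n$ is the average of $\mathcal N^n$ over $I_j$.

At every step, $Y^n$, $R^n$ and $Z_x$ have compact support. For a weight $\omega$, write $\omega_j=\omega(x_j)$ and define
$$
L^n=\sum_j\omega_j|\gamma_j^n|,\qquad J^n=2h\sum_j\omega_j|Y_j^n|,
$$
$$
Q^n=\sum_{j<l}\omega_je^{-2(x_l-x_j)}\mathcal D(\gamma_j^n,\gamma_l^n).
$$
The sum $L^n+J^n$ is equivalent to $\|Y^n\|_\omega$. If $\|Y^n\|_*\le C\kappa$, then $Q^n\le C\kappa L^n$.

**Lemma 3.3.** *There are constants $C_0,c_0,c>0$ with the following property. Suppose that $\|Y^n\|_*\le\kappa$ and that $\|Z\|_{2,*}+\|Z_t\|_{L^\infty}\le\kappa$ on $[t_n,t_{n+1}]$. If $\kappa$ and $h$ are small, then for every weight the functional $\Upsilon^n=L^n+C_0Q^n+c_0J^n$ satisfies*
$$
\Upsilon^{n+1}\le(1-c\tau)\Upsilon^n .
$$

*Proof.* *Step 1: variation of the background.* The integral of $|Y^{n+1}-Y^n|$ over any unit interval is at most $C\kappa\tau$. Hence
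$$
|X^{n+1}-X^n|\le C\kappa\tau,\qquad |X^n_x|+|X^{n+1}_x|\le C\kappa . \tag{3.12}
$$

*Step 2: one interaction.* The sampling point divides each fan into a left part and a right part, $\gamma_j^n=\beta_j^-+\beta_j^+$. The two parts have the same signs componentwise, and $\mathcal D(\beta_j^-,\beta_j^+)=0$.

At a new node $x_j$, with $j+n$ odd, the incoming waves are $\beta=\beta_{j-1}^+$ and $\beta'=\beta_{j+1}^-$. Put
$$
s_j=|\beta|+|\beta'|,\qquad \mathcal D_j=\mathcal D(\beta,\beta').
$$
The waves $\beta$ join $\tilde Y_{j-1}$ to $Y_j^n$ over the background $X^n(x_{j-1})$. The waves $\beta'$ join $Y_j^n$ to $\tilde Y_{j+1}$ over the background $X^n(x_{j+1})$.

By (3.12) and the Lipschitz continuity of $\mathcal M$, replacing both backgrounds by $\bar X=X^{n+1}(x_j)$ changes these strengths by at most $C\kappa\tau s_j$. Lemma 2.3 then gives
$$
|\Omega(\bar X+\tilde Y_{j-1},\bar X+\tilde Y_{j+1})-\beta-\beta'|\le C\mathcal D_j+C\kappa\tau s_j .
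$$
The source step moves each state by $O(\kappa\tau)$. It replaces the jump $\tilde Y_{j+1}-\tilde Y_{j-1}$ by
$$
(I+\tau B_d)(\tilde Y_{j+1}-\tilde Y_{j-1})+\tau(\mathcal N^n_{j+1}-\mathcal N^n_{j-1}).
$$
Since $\mathcal M=I+O(\kappa)$, we conclude that
$$
\gamma_j^{n+1}=(I+\tau B_d)(\beta+\beta')+e_j, \tag{3.13}
$$
where
$$
|e_j|\le C\big(\mathcal D_j+\kappa\tau s_j+\tau|\mathcal N_{j+1}^n-\mathcal N_{j-1}^n|\big).
$$
Let $\mathcal I=\sum\omega_j\mathcal D_j$. By (3.6),
$$
\sum_j\omega_j|e_j|\le C\mathcal I+C\kappa\tau\|Y^n\|_\omega . \tag{3.14}
$$
The same bounds show that the sum of the $|\gamma_j^{n+1}|$ over any unit interval is at most $C\kappa$.

*Step 3: the linear functionals.* Moving a wave by $h$ changes its weight by a factor of at most $e^{\mu h}$. By the choice of $\mu$,
$$
(1-a\tau)e^{\mu h}\le1-a\tau/2 .
$$
Thus (3.13) and (3.14) give
$$
L^{n+1}\le(1-a\tau/2)L^n+C\mathcal I+C\kappa\tau\|Y^n\|_\omega . \tag{3.15}
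$$
The state $\tilde Y_j$ differs from $\frac12(Y_{j-1}^n+Y_{j+1}^n)$ by at most $C|\gamma_j^n|$. Therefore
$$
J^{n+1}\le(1-a\tau/2)J^n+C\tau L^n+C\kappa\tau\|Y^n\|_\omega . \tag{3.16}
$$

*Step 4: the interaction potential.* The kernel $\omega_je^{-2(x_l-x_j)}$ is bounded by $\min\{\omega_j,\omega_l\}e^{-(x_l-x_j)}$, and both the old and the new strengths have sums at most $C\kappa$ over unit intervals. Consequently, replacing every $\gamma_j^{n+1}$ in $Q^{n+1}$ by $\beta_{j-1}^++\beta_{j+1}^-$ produces an error of at most
$$
C\kappa\sum\omega_j(|e_j|+\tau s_j).
$$

After this replacement, expand by subadditivity into pairs of pieces $\beta^\pm$. Two pieces from the same old fan contribute zero. Every other pair already occurs in $Q^n$, and its kernel has changed by a factor of at most $e^{Ch}$. The pairs that meet at a new node no longer occur, and they contributed at least $\mathcal I/2$ to $Q^n$. Hence
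$$
Q^{n+1}\le e^{Ch}(Q^n-\mathcal I/2)+C\kappa\mathcal I+C\kappa\tau\|Y^n\|_\omega .
$$
Using $Q^n\le C\kappa L^n$, we obtain for small $\kappa$
$$
Q^{n+1}\le Q^n-\mathcal I/4+C\kappa\tau\|Y^n\|_\omega . \tag{3.17}
$$

Choose $C_0$ large, so that $\mathcal I$ is eliminated between (3.15) and (3.17). Choose $c_0$ small, so that the term $C\tau L^n$ in (3.16) is absorbed by (3.15). Then
$$
\Upsilon^{n+1}\le\Upsilon^n-\tfrac a4\tau(L^n+c_0J^n)+C\kappa\tau(L^n+J^n).
$$
For small $\kappa$ this proves the lemma. ∎

We now argue by induction on $n$. Suppose that
$$
\|Y^m\|_\omega\le C_1e^{-ct_m}T_\omega\qquad\text{for } m\le n \text{ and every weight},
$$
and that $Z$ has been constructed on $[0,t_n]$ and is small there in $\|\cdot\|_{2,*}$.

Lemma 3.1 bounds $R^0,\dots,R^n$. Lemma 3.2 then extends $Z$ to $[0,t_{n+1}]$, with the bound $C_2\delta$ in (3.9). Here $C_2$ depends only on $C_1$. If $\delta$ is small, Lemma 3.3 applies at all steps up to $n$ and yields $\Upsilon^{n+1}\le e^{-ct_{n+1}}\Upsilon^0$.

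The functional $\Upsilon^n$ is equivalent to $\|Y^n\|_\omega$ with fixed constants. By (3.11), the induction therefore closes for a fixed $C_1$. Together with (3.10), this proves (3.7) and (3.8) for the approximations, uniformly in $h$ and in the sampling.

### 3.4 Convergence of the scheme

On each rectangle $I_j\times[t_n,t_{n+1})$ with $j+n$ even, let $U^h$ be the Riemann solution used in the scheme. Write $U^h=\hat X^h+Y^h$, where $\hat X^h=X^n(x_j)$ on that rectangle.

The functions $Y^h$ have uniformly bounded local variation in $x$. Up to an error $O(h)$, they are uniformly Lipschitz in time with values in $L^1_{\rm loc}$. Along a subsequence, $Y^h\to Y$ in $L^1_{\rm loc}$, uniformly on bounded time intervals. The approximations of $Z$ converge locally uniformly. Their $x$-derivatives converge in $L^1_{\rm loc}$, by (3.9).

It follows that $X^n$, $X_x^n$, $\mathcal N^n$ and $R^n$ converge in $L^1_{\rm loc}$ to the corresponding expressions in $(Z,Y)$. In particular, the first equation of (3.2) holds. So do (3.3), (3.7) and (3.8).

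Let $(\tilde\eta,\tilde q)$ be either $(\eta,q)$ or one of the pairs $\pm(U_i,F_i)$. Inside each rectangle, $\tilde\eta(U^h)_t+\tilde q(U^h)_x\le0$. There are three contributions on the edges.

*(a) Jumps of $\hat X^h$.* These have size $O(h)$, by (3.12). Divided by the mesh sizes, they are bounded and converge weakly-$*$ to $X_t$ and $X_x$. They are multiplied by values of $D\tilde\eta$ and $D\tilde q=D\tilde\eta\,DF$, which converge strongly. Also, $Y^h$ does not jump across vertical edges. The limit of this contribution is
$$
D\tilde\eta(U)\,(X_t+DF(U)X_x).
$$

*(b) The source step.* This contribution converges to $D\tilde\eta(U)(B_dY+\mathcal N)$.

*(c) The sampling.* Against a test function $\psi$, it contributes $\sum_n\mathsf e_n$, where
$$
\mathsf e_n=\sum_j\int_{I_j}\psi(x,t_{n+1})\big[\tilde\eta(X^n(x_j)+\tilde Y_j)-\tilde\eta(U^h(x,t_{n+1}-))\big]dx .
$$
We have $\mathsf e_n=O(h)$. Its expectation, conditional on $\theta_0,\dots,\theta_{n-1}$, is $O(h^2)$. As in [14], the sum thus has mean square $O(h)$. Before extracting the limit above, choose a sequence $h\to0$ and a sampling for which these sums tend to zero for a countable dense set of test functions.

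We arrive at
$$
\tilde\eta(U)_t+\tilde q(U)_x\le D\tilde\eta(U)\,\Sigma,\qquad \Sigma=X_t+DF(U)X_x+B_dY+\mathcal N . \tag{3.18}
$$
The linear entropies give $U_t+F(U)_x=\Sigma$. By (3.5), this is the second equation of (3.2). Then (3.4) shows that $\Sigma=G(U)$, so (3.18) with $\tilde\eta=\eta$ is the entropy inequality. This completes the proof of Proposition 3.1 and of Theorem 1.1. ∎

## 4. Proofs of Theorems 1.2 and 1.3

### 4.1 The relaxation limit

We first keep $\varepsilon=1$. Apply Lemma 2.2 to the difference $Z-Z'$ of the regular parts of two solutions. By (3.7),
$$
\|(Z-Z')(t)\|_{L^1}\le C\|(Z-Z')(0)\|_{L^1}+C(\mathrm{TV}\,U_0+\mathrm{TV}\,U_0').
$$
Using (1.8) and scaling back, we obtain (1.9).

Next, the function $Z^\perp=Z-E(\mathbf 1\cdot Z)$ takes values in $\mathbf 1^\perp$ and satisfies
$$
Z^\perp_t=BZ^\perp+O(\delta|Z^\perp|)+O(|Z_x|+|R|).
$$
The matrix $B$ is stable on $\mathbf 1^\perp$. Integrating in time and scaling back, we find for every bounded interval $I$ that
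$$
\|U^\varepsilon(t)-E(\mathbf 1\cdot U^\varepsilon(t))\|_{L^1(I)}\le C|I|e^{-ct/\varepsilon}+C\varepsilon\,\mathrm{TV}\,U_0 . \tag{4.1}
$$
By (1.7) and the conservation law, the functions $\mathbf 1\cdot U^\varepsilon$ are bounded in BV and uniformly Lipschitz in time in $L^1$. A subsequence therefore converges to a weak solution $v$ of (1.5) with the required data. By (4.1) and (1.8), both $U^\varepsilon$ and $Z^\varepsilon$ converge to $E(v)$ for $t>0$.

Let $k$ be a constant with $|k|\le C\delta_0$, a range containing all values of $v$. Apply Lemma 2.2 to $Z-E(k)$. The quantities
$$
\eta_k=\sum|\xi_i|,\qquad q_k=\sum\bar\lambda_i|\xi_i|
$$
are continuous functions of $Z$. In the original variables, $\eta_k(Z^\varepsilon)_t+q_k(Z^\varepsilon)_x$ is bounded above by a measure of total mass at most $C\varepsilon\,\mathrm{TV}\,U_0$.

At $Z=E(v)$, all the $\xi_i$ have the sign of $v-k$. Hence
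$$
\eta_k=|v-k|,\qquad q_k=\operatorname{sgn}(v-k)\,(F_e(v)-F_e(k)).
$$
Thus $v$ satisfies Kruzhkov's inequalities. His uniqueness theorem [17] shows that the whole family converges. ∎

### 4.2 Proof of (1.12)

We take $\alpha=1$ and use the weighted energy method of [23, 25], combined with Duhamel's formula. The decomposition (1.8) replaces the estimates of higher derivatives.

The profile $\varphi$ exists and is unique [12]. It satisfies [15]
$$
\sum_{l=1}^4|\varphi^{(l)}(\xi)|\le C|v_+-v_-|e^{-c\xi^2}. \tag{4.2}
$$
Write
$$
P(v,u)=p(v)-g(u)f(v),\qquad U=(v,u),\qquad \tilde U=(\tilde v,\tilde u)=(\bar v+\hat v,\bar u+\hat u).
$$
Then $V_t=z$, and
$$
z_t+z+(P(U)-P(\tilde U))_x=r_{1,x}+r_2, \tag{4.3}
$$
where
$$
r_1=p(\bar v)_t+g(\bar u)f(\bar v),\qquad r_2=(P(\bar v,\bar u)-P(\tilde U))_x .
$$
By (4.2),
$$
\|r_1\|\le C(1+t)^{-\frac34},\qquad \|r_{1,x}\|\le C(1+t)^{-\frac54},\qquad \|r_2\|_{L^1\cap L^2}\le Ce^{-t},
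$$
$$
|\tilde U_t|\le C\delta(1+t)^{-1},\qquad |\tilde U_x|\le C\delta .
$$
Since $U(t)$ has bounded variation, (4.3) shows that $z$, $V$ and $V_x$ remain in $L^1\cap L^\infty$.

Put
$$
\Pi=P(v,\tilde u)-P(\tilde v,\tilde u),\qquad b=\int_0^1P_u(v,\tilde u+\theta z)\,d\theta,
$$
$$
\Psi=-\int_{\tilde v}^v\big(P(s,\tilde u)-P(\tilde v,\tilde u)\big)ds .
$$
Then $P(U)-P(\tilde U)=\Pi+bz$ and $|b|\le C\delta$. Moreover, $\Psi$ is comparable to $V_x^2$.

Multiplying the absolutely continuous part of (4.3) by $z$, we obtain almost everywhere
$$
\big(\tfrac12z^2+\Psi\big)_t+\big(z\Pi+\tfrac12bz^2\big)_x+z^2=-\tfrac12b_xz^2+O(|\tilde U_t|V_x^2)+z(r_{1,x}+r_2).
$$
By (1.8), $|b_x|\le C\delta+C|W_x|$. By the chain rule for BV functions and the equation, the singular part of the left side is bounded by $C$ times the singular part of $|W_x|$. All errors involving $W_x$ therefore integrate to $O(e^{-ct})$. For $\mathcal E=\int(\frac12z^2+\Psi)\,dx$ we get
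$$
\mathcal E'+\tfrac12\|z\|^2\le C\delta(1+t)^{-1}\mathcal E+C(1+t)^{-\frac52}. \tag{4.4}
$$

Multiplying (4.3) by the Lipschitz function $V$ gives
$$
\frac d{dt}\int\big(\tfrac12V^2+Vz\big)dx+c\|V_x\|^2\le C\|z\|^2+C(1+t)^{-\frac32}+Ce^{-t}\|V\| .
$$
Add a small fixed multiple of this inequality to (4.4). We obtain a functional $\mathcal H$, comparable to $\|V\|^2+\mathcal E$, which is bounded by Gronwall's inequality. Consequently,
$$
\mathcal H'+c\mathcal E\le C(1+t)^{-\frac32},\qquad \int_0^\infty\mathcal E\,dt\le C . \tag{4.5}
$$

Let $c_*^2=-p'(v_*)$. Equation (4.3) can be written as
$$
V_{tt}+V_t-c_*^2V_{xx}=(r_1+\mathsf n)_x+r_2,\qquad |\mathsf n|\le C\delta(|V_x|+|z|).
$$
The fundamental solution $\mathcal G$ of the operator on the left satisfies [21]
$$
\|\mathcal G*w\|+\|\mathcal G_t*w\|\le C(1+t)^{-\frac14}\|w\|_{L^1\cap L^2},\qquad \|\mathcal G_x*w\|\le C(1+t)^{-\frac12}\|w\| .
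$$
Define $\mathfrak m(t)=\sup_{s\le t}(1+s)^{3/4}\mathcal E(s)^{1/2}$. Below, $C'$ denotes constants depending only on the system. Duhamel's formula yields
$$
\|V(t)\|\le(C+C'\delta\,\mathfrak m(t))(1+t)^{-\frac14}. \tag{4.6}
$$

Multiply the differential inequality in (4.5) by $1+t$, integrate, and use (4.6). This gives
$$
\int_0^t(1+s)\mathcal E\,ds\le(C+C'\delta^2\mathfrak m(t)^2)(1+t)^{\frac12}.
$$
Now multiply (4.4) by $(1+t)^2$ and integrate:
$$
(1+t)^2\mathcal E(t)+\tfrac12\int_0^t(1+s)^2\|z\|^2ds\le(C+C'\delta^2\mathfrak m(t)^2)(1+t)^{\frac12}.
$$
Hence $\mathfrak m^2\le C+C'\delta^2\mathfrak m^2$. For small $\delta$, it follows that $\mathfrak m$ is bounded, and (1.12) is proved. ∎

The same argument applies, with $W=0$, to the classical solutions of Lemma 3.2 with $R=0$.

### 4.3 Proof of (1.11)

We now write $Z=(Z^1,Z^2)$ in the variables $(v,u)$. By (1.1) and (1.7), the functions $v(t)-v_0$ and $u(t)-e^{-t}u_0$ are integrable. So $U(t)$ and $Z(t)$ have the limits $(v_\pm,e^{-t}u_\pm)$ at $\pm\infty$.

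Fix a small $\zeta>0$, and choose $s$ so large that
$$
e^{-s}|u_\pm|+\int_s^\infty\|R\|_{L^1}dt\le\zeta .
$$
Outside a large interval, $Z(s)$ is within $2\zeta$ of $(v_\pm,0)$.

The vector $(1,0)$ lies in the interior of the cone spanned by the normalized eigenvectors. Fix a large constant $C_3$, and choose distinct numbers
$$
v_\pm^\sharp\in[v_\pm+C_3\zeta,\;v_\pm+2C_3\zeta].
$$
Using a cutoff far from the origin, join a fine mollification of $Z(s)+(C_3\zeta,0)$ to the constants $(v_\pm^\sharp,0)$. This produces smooth data $Z^\sharp(s)$ that are constant near $\pm\infty$. Their distance from $(v_*,0)$ in $\|\cdot\|_{2,*}$ is $O(\delta+\zeta)$. All components of $Z(s)-Z^\sharp(s)$ in the basis of Lemma 2.2 are nonpositive.

Let $Z^\sharp$ be the global unforced solution with these data, given by Lemma 3.2. Inequality (2.2) gives
$$
\|(Z^1-Z^{\sharp1})^+(t)\|_{L^1}\le C\zeta\qquad\text{for }t\ge s .
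$$
Both functions are uniformly Lipschitz, so $Z^1\le Z^{\sharp1}+C\sqrt\zeta$.

Since $v_+^\sharp\ne v_-^\sharp$, a suitable shift makes $Z^\sharp(s)$ satisfy the hypotheses of (1.12). Hence $Z^{\sharp1}$ converges in $L^2$ to a diffusion wave with end states $v_\pm^\sharp$. By the Lipschitz bound, the convergence is uniform.

Fixed shifts in $x$ or $t$ do not affect this uniform limit. By (4.2) and uniqueness, the profile $\varphi$ depends continuously in $L^\infty$ on its end states. Using also $\|W(t)\|_{L^\infty}\to0$ and letting $\zeta\to0$, we obtain
$$
\limsup_{t\to\infty}\,\sup_x\,(v-\bar v)\le0 .
$$
A lower barrier gives the opposite inequality. This completes the proof of Theorem 1.3. ∎
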